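\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\conf}{\mathfrak{c}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Div}{\operatorname{div}}
\def\J{{\sf J}}
\def\Rho{{\sf P}}
\def\sa{{\sf a}}
\def\sbb{{\sf b}}
\def\scc{{\sf c}}

\numberwithin{theorem}{section} \numberwithin{equation}{section}

\title[Global conformal invariants of submanifolds]{The decomposition of extrinsic $Q$-curvatures and of all global conformal invariants of submanifolds}
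\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical extrinsic $Q$-curvature of a four-dimensional hypersurface is known to be the sum of a multiple of the Pfaffian, a local conformal invariant and a divergence. We prove this decomposition for every natural scalar with conformally invariant integral, in every dimension and codimension. This settles conjectures of Juhl and of Case, Graham, Kuo, Tyrrell and Waldron. We also show that the even local invariants which occur all come from the extrinsic ambient space, and we classify the conformal anomalies of submanifolds. The proofs do not use the theorem of Alexakis, which is the case of codimension zero.
\end{abstract}

\maketitle

\section{The results}\label{results}

On a Riemannian four-manifold $(M,h)$, Branson's $Q$-curvature satisfies
$$
   Q_4 = 2\J^2 - 2|\Rho|^2 - \Delta(\J) = 2 \Pf - \tfrac14 |W|^2 - \delta (d\J).
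$$
Here $\Rho$ is the Schouten tensor, $\J$ its trace, $W$ the Weyl tensor and $\delta$ the divergence. In even dimension $n$, we normalize the Pfaffian by $\int_M \Pf dvol_h = (2\pi)^{n/2}\chi(M)$. For odd $n$, we set $\Pf=0$. Thus $Q_4$ is the sum of a multiple of $\Pf$, a local conformal invariant and a divergence. Deser and Schwimmer \cite{DS} conjectured, and Alexakis \cite{A} proved, that in even dimensions every Riemannian invariant with conformally invariant integral has this form.

For a hypersurface $\iota: M^n \hookrightarrow (X,g)$ with a unit normal, the singular Yamabe problem gives rise to a critical extrinsic conformal Laplacian ${\bf P}_n$ and a critical extrinsic $Q$-curvature ${\bf Q}_n$ for all $n \ge 2$ \cite{GW1,GW2,JO}. Both are natural, ${\bf P}_n$ is self-adjoint and annihilates constants, and
\begin{equation}\label{Q-law}
   e^{n\iota^*(\varphi)} {\bf Q}_n(e^{2\varphi}g) = {\bf Q}_n(g) \pm {\bf P}_n(g)(\iota^*\varphi).
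\end{equation}
Hence $\int_M {\bf Q}_n dvol_h$ is conformally invariant, where $h = \iota^* g$. Juhl \cite[Theorem 1.6]{J1} derived a decomposition of Deser--Schwimmer type for ${\bf Q}_4$ from explicit formulas, which were completed in \cite{BGW,J2}. In \cite{J2} he conjectured such a decomposition of ${\bf Q}_n$ in higher dimensions.

Case, Graham, Kuo, Tyrrell and Waldron \cite[Conjecture 1.1]{CGKTW} extended the conjecture to all global conformal invariants of even-dimensional submanifolds of any codimension, and proved it for $n=2$ and $n=4$. Certain integrands without derivatives of curvature had been treated by Mondino and Nguyen \cite{MN}. As far as we know, both conjectures have remained open for $n \ge 6$; see \cite{CKLTY} for a recent account.

We fix the following terminology. Let $\iota: M^n \to (X^d,g)$ be an immersion of codimension $m=d-n$ with second fundamental form $L$. A bar marks curvature quantities of $g$, and $\nabla$ is the induced connection on $TM$ and on the normal bundle $NM$. A {\em natural} tensor is a universal linear combination of contractions of products of the tangential and normal components of the tensors $\bar\nabla^k \bar R$ and $\nabla^k L$. The contractions may use the metrics and also the volume forms of $TM$ and $NM$, which are then assumed to be oriented. A tensor is {\em even} if it depends on neither orientation. Natural differential operators are defined in the same way.

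A natural scalar $I$ has {\em weight} $w$ if $I(c^2g) = c^{-w} I(g)$ for constants $c>0$.\footnote{This is weight $-w$ in \cite{CGKTW,CKLTY}.} It is a {\em local conformal invariant} if $e^{w\iota^*(\varphi)} I(e^{2\varphi}g) = I(g)$ for all $\varphi \in C^\infty(X)$. Our main result is the following.

\begin{theorem}\label{main}
Let $n \ge 1$ and $m \ge 0$. Let $I$ be a natural scalar such that $\int_M I dvol_h$ is invariant under conformal changes of $g$ for all closed $M^n \to X^{n+m}$. Then
\begin{equation}\label{deco}
   I = c \Pf + \I + \delta(V)
\end{equation}
with a constant $c$, the Pfaffian of $h$, a local conformal invariant $\I$ of weight $n$ and a natural vector field $V$ on $M$. If $I$ is even or odd under reversal of one of the two orientations, then $\I$ and $V$ can be chosen with the same parity.
\end{theorem}

For even $n$, even $I$ and $m \ge 1$, this is the conjecture of \cite{CGKTW}. The theorem also covers odd $n$ and orientation-dependent scalars. The proof uses the hypothesis only for the equator $S^n \subset S^d$ with arbitrary metrics on $S^d$.

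Next, we determine the local invariants in \eqref{deco}. Let $n \ge 2$ and $m \ge 1$. Then $M$ extends to a formally minimal homogeneous submanifold $\tilde M^{n+2}$ of the Fefferman--Graham ambient space of $X$ \cite{CGK,CKLTY}. Write an even natural scalar $J$ of weight $w \le n$ as a linear combination of complete contractions of the tensors $\bar\nabla^k\bar R$ and $\nabla^k L$. Evaluate the same contractions for $\tilde M$, and restrict to $M$. By \cite[Theorem 1.1]{CKLTY}, the result $\tilde J$ is an even local conformal invariant of weight $w$.

\begin{theorem}\label{local}
Let $n \ge 2$, $m \ge 1$ and $w \le n$. Then $\tilde J$ is the only even local conformal invariant of weight $w$ which agrees with $J$ at all points where $\overline{\Ric}$ and the mean curvature vanish to infinite order. In particular, every even local conformal invariant $\I$ of weight at most $n$ arises from the ambient construction: $\I = \tilde\I$.
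\end{theorem}

This confirms the expectation stated in \cite{CKLTY} after Theorem 1.1 there. The intrinsic counterpart is due to Bailey, Eastwood and Graham \cite{BEG}; see also \cite{FG}. By Theorems \ref{main} and \ref{local}, the even global conformal invariants are exactly the functionals
$$
   c\, \chi(M) + \int_M \tilde J dvol_h, \qquad \mbox{$J$ of weight $n$}.
$$

The method also solves the Wess--Zumino consistency condition. For a functional $\mathcal F$ of the metric, let $\mathcal F^\bullet[\psi] = (d/dt)|_0 \mathcal F(e^{2t\psi}g)$.

\begin{theorem}\label{anomaly}
Let $n \ge 2$ and $m \ge 1$. Let $A: C^\infty(X) \to C^\infty(M)$ be a natural linear differential operator of weight $n$ such that $(\int_M A(\varphi) dvol_h)^\bullet[\psi]$ is symmetric in $\varphi$ and $\psi$ for all closed $M$. Then
$$
   \int_M A(\varphi) dvol_h = \int_M \varphi \, (c \Pf + \I) dvol_h + \Big(\int_M E dvol_h\Big)^\bullet[\varphi]
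$$
with a constant $c$, a local conformal invariant $\I$ and a natural scalar $E$, both of weight $n$.
\end{theorem}

The intrinsic version is due to Boulanger \cite{B}, and the case $n=4$ was worked out in \cite{CHORS}. For the extrinsic $Q$-curvatures, we obtain Juhl's conjecture together with a description of the divergence term which he observed for $n=4$ in \cite{J2}. For even $n$, we normalize ${\bf Q}_n$ so that it reduces to Branson's $Q_n$ in the Poincar\'e--Einstein case.

\begin{cor}\label{Q}
For every $n \ge 2$, there are a local conformal invariant $\I_n$, a natural vector field $V_n$ and a natural scalar $E_n$ such that
$$
   {\bf Q}_n = (n-2)!! \Pf + \I_n + \delta(V_n)
$$
and, for closed $M$,
$$
   \int_M \varphi\, \delta(V_n) dvol_h = \Big(\int_M E_n dvol_h\Big)^\bullet[\varphi].
$$
\end{cor}

This is an existence statement: we do not obtain a closed formula for $\I_n$. Our last result concerns manifolds with boundary.

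\begin{cor}\label{boundary}
Let $I$ be an even natural scalar of Riemannian $(n+1)$-manifolds, and let $I'$ be a natural scalar of hypersurfaces with a unit normal which does not depend on their orientation. Assume that $\int_X I dvol_g + \int_{\partial X} I' dvol_h$ is conformally invariant for all compact $X$ with possibly empty boundary. Then this functional equals
$$
   c \, \chi(X) + \int_X \I dvol_g + \int_{\partial X} \I' dvol_h
$$
with a constant $c$ and local conformal invariants $\I$ and $\I'$.
\end{cor}

\section{Proofs}\label{proofs}

We work in a double complex whose differentials are the divergence $\delta$ and the conformal variation $s$. This is the method of descent equations, which was applied to the intrinsic problem by Boulanger \cite{B} and by Boulanger, Fran\c{c}ois and Lazzarini \cite{BFL}. The main difficulty is to control the cohomology of $s$ in all degrees in the curvature. To leading order, $\delta$ is given by translations and $s$ by special conformal transformations. We show that a duality interchanges the two in the relevant weights (Lemma \ref{dual}). Both differentials then lead to the homology of finite-dimensional modules.

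\subsection{The double complex}

Indices $a,b$ are tangential, $i$ is normal, and $A,B$ are arbitrary. Let $g_0$ be the Euclidean metric on $\R^d = \R^n \oplus \R^m$, and let $\Pol = \bigoplus \Pol_k$ be the space of polynomials on $\R^d$. All duals are graded duals. The group $G$ is either $O(n) \times SO(m)$ or $O(n) \times O(m)$.

We write a symmetric $2$-tensor with polynomial coefficients as $\gamma(x,y) = \gamma_{AB}(x) y^A y^B$. Then $\Lie_\xi g_0 = 2 (y\cdot\partial_x)(\xi \cdot y)$. Let $\N_k$ consist of those $\gamma$ of degree $k$ in $x$ which satisfy $(x \cdot \partial_y)\gamma=0$. In the Fischer inner product, multiplication by a variable is adjoint to differentiation. So $x\cdot\partial_y$ is adjoint to $y\cdot\partial_x$, and $\N = \bigoplus \N_k$ is a complement to the space of all $\Lie_\xi g_0$. By Pieri's rule, $\N_0=\N_1=0$, and for $k \ge 2$ the space $\N_k$ is the irreducible $GL(d)$-module with Young diagram $(k,2)$.

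An adapted orthonormal frame at $p \in M$ defines geodesic normal coordinates on $X$. In these coordinates, $g = g_0+\gamma$, where the homogeneous Taylor components of $\gamma$ lie in $\N$. Moreover, $M$ is the graph of a map $u = O(|x|^2)$ from $\R^n$ to $\R^m$. Every finite jet of such a pair $(\gamma,u)$ occurs at a point of $S^n \subset S^d$ for some metric on $S^d$. The Taylor coefficients of $\gamma$, $u$ and $\varphi - \varphi(p)$, for $\varphi \in C^\infty(X)$, span the spaces
\begin{align*}
   U_1 & = \N^* = \big( (\Pol \otimes S^2\R^d)/\{\Lie_\xi g_0\} \big)^*, \\
   U_2 & = \big( \{\mbox{polynomial maps } \R^n \to \R^m\}/\{\mbox{affine maps}\} \big)^*, \\
   \Phi & = (\Pol/\R)^*.
\end{align*}
Functions and symmetric tensors of degree $k$ are given weight $k$. Vector fields and maps $u$ of degree $k$ are given weight $k-1$. Linear forms inherit these weights. We set
$$
   \B^q = S(U_1 \oplus U_2) \otimes \Lambda^q \Phi, \qquad \B = \textstyle\bigoplus_q \B^q .
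$$
The part $\B_w$ of weight $w$ is finite-dimensional. An element of $\B^q$ is a universal function on the bundle of adapted frames which is multilinear and alternating in $q$ functions on $X$, and vanishes if one of them is constant.

Let $R'$ be the linearized curvature at $g_0$. With the appropriate sign convention for $L$, we have at $p$
\begin{equation}\label{leading}
\begin{aligned}
   \bar\nabla^k \bar R & = \partial^k R'(\gamma)(0) + O(\gamma^2), \\
   \nabla^k L & = \partial^{k+2} u(0) + O(\gamma) + O(u^2), \\
   \bar\nabla^{k+1}\varphi & = \partial^{k+1} \varphi(0) + O(\gamma).
\end{aligned}
\end{equation}
The error terms are polynomials in Taylor coefficients. By irreducibility, $R'$ is injective on $\N_k$. Hence the leading terms span $U_1$, $U_2$ and $\Phi$, and the components of the left-hand sides generate $\B$. By Weyl's theorem, the $G$-invariant tensors with coefficients in $\B^0$ are the natural tensors which do not depend on the orientation of $TM$, or the even ones, according to the choice of $G$.

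Covariant differentiation along $M$ defines derivations $\nabla_a$ of $\B$. Indeed, on the components of a tensor $T$ on $X$ they act by $\bar\nabla_a T + L * T$, where $*$ denotes a sum of contractions.

Functions $\psi$ with $\psi(p)=0$ act by $g \mapsto e^{2\psi}g$ on the metrics for which a given frame at $p$ is orthonormal. For $T \in \B^q$, we define
$$
   (sT)(\varphi_0,\dots,\varphi_q) = \sum_\nu (-1)^\nu \, T(\varphi_0,\dots,\widehat{\varphi_\nu},\dots,\varphi_q)^\bullet[\varphi_\nu - \varphi_\nu(p)].
$$
This is the Chevalley--Eilenberg differential of an abelian Lie algebra. Thus $s$ is a graded derivation of $\B$ with $s^2=0$. It preserves weights and commutes with $G$. The local conformal invariants are the natural scalars which it annihilates. Now let
$$
   C^{j,q} = \big(\Lambda^j \R^n \otimes \B^q_{n-j}\big)^G .
$$
Elements of $C^{j,q}$ are $j$-vector fields on $M$. We have $s: C^{j,q} \to C^{j,q+1}$ and
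$$
   \delta: C^{j,q} \to C^{j-1,q}, \qquad (\delta T)^{a_2 \dots a_j} = \nabla_a T^{a a_2 \dots a_j}.
$$
The weight is chosen so that $T \otimes dvol_h$ is invariant under constant rescalings of $g$. Hence $sT \otimes dvol_h$ is the alternating sum of the conformal variations of $T \otimes dvol_h$. On multivector densities, the divergence corresponds to the exterior derivative and does not depend on the metric. Therefore $\delta^2=0$ and $s\delta = \delta s$.

\subsection{The homology of the divergence}

By a {\em module} we mean a graded representation $Y$ of $G$ with commuting operators $D_1,\dots,D_n$ of weight $1$ which transform as a vector. Its weights are assumed to be bounded below and of finite multiplicity. On tensor products, the $D_a$ act by the Leibniz rule. Let $H_j(Y)$ be the homology of the Koszul complex $\Lambda^j\R^n \otimes Y$, whose differential is contraction with $(D_1,\dots,D_n)$. Here $\Lambda^j\R^n$ has weight $j$. We call $Y$ an {\em $r$-th syzygy} of $F$ if there is an exact sequence of modules
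$$
   0 \to Y \to Y_{r-1} \to \dots \to Y_0 \to F \to 0
$$
in which all $Y_\nu$ are free over $\R[D] = \R[D_1,\dots,D_n]$.

\begin{lem}\label{syz}
If $Y$ is an $r$-th syzygy of $F$, then $H_j(Y) \simeq H_{j+r}(F)$ for $j \ge 1$, as graded representations of $G$. If also $Y'$ is an $r'$-th syzygy of $F'$, then $Y \otimes Y'$ is an $(r+r')$-th syzygy of $F \otimes F'$.
\end{lem}

\begin{proof}
Free modules have no homology in positive degrees, so the first claim follows from the long exact sequences. Filtering by the degree in $\R[D]$ shows that $\R[D] \otimes Y'$ is freely generated by $1 \otimes Y'$. Hence the tensor product of a free module with any module is free. Now tensor the sequence for $Y$ with $Y'$, tensor the sequence for $Y'$ with $F$, and splice the results at $F \otimes Y'$.
\end{proof}

The spaces $U_1$, $U_2$ and $\Phi$ are modules, with $D_a$ the transpose of $\partial_a$. The next result is a Poincar\'e lemma for natural tensors. Results of this kind go back to Gilkey \cite{Gi}.

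\begin{prop}\label{exact}
The complex $(C^{\bullet,q},\delta)$ is exact at $C^{j,q}$ for all $j \ge 1$ and $q \ge 0$.
\end{prop}

\begin{proof}
Give $U_1$, $U_2$ and $\Phi$ the degrees $2$, $1$ and $0$, and filter $\B$ by the lowest degree which occurs. By \eqref{leading}, $\nabla_a$ preserves this filtration and induces $D_a$ on the associated graded algebra. Symmetric and exterior powers are direct summands of tensor powers. So it suffices to prove that $H_j(Y)$ has no $O(n)$-invariants of weight $n$, where
$$
   Y = U_1^{\otimes k} \otimes U_2^{\otimes l} \otimes \Phi^{\otimes q}.
$$

The duals of the spaces of polynomials on $\R^n$ and $\R^d$ are free over $\R[D]$. Hence $U_1$ is a second syzygy of the dual of the space of Killing fields of $\R^d$. Likewise, $U_2$ is a first syzygy of the dual of the space of affine maps, and $\Phi$ is a first syzygy of $\R$. Lemma \ref{syz} gives $H_j(Y) \simeq H_{j+2k+l+q}(F)$. Here all weights of $F$ are non-positive, and its part of weight zero is
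$$
   F_0 = (\Lambda^2 \R^d)^{\otimes k} \otimes (\R^n \otimes \R^m)^{\otimes l}.
$$
The only chains of weight $n$ are those in $\Lambda^n \R^n \otimes F_0$. Thus we may assume that $j+2k+l+q=n$. An $O(n)$-invariant chain corresponds to an element of $F_0$ which is odd under each of the $n$ coordinate reflections. This requires at least $n$ tangential indices. But there are at most $2k+l<n$ of them.
\end{proof}

We shall also integrate by parts. Let $T(\varphi_1,\dots,\varphi_q)$ be a natural scalar multilinear differential operator. By induction on the order, every derivative of $\varphi_1$ is a combination, with coefficients in $\B^0$, of the functions $\nabla_{a_1} \cdots \nabla_{a_k}(\partial_{i_1} \cdots \partial_{i_l}\varphi_1)$. The Leibniz rule and averaging over the structure group therefore give
\begin{equation}\label{parts}
   T = \delta(T') + \sum_{l \ge 0} B_l^{i_1 \dots i_l} \partial_{i_1} \cdots \partial_{i_l} \varphi_1 .
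\end{equation}
Here $T'$ and the symmetric tensors $B_l$ are natural and have the same parities as $T$, and the $B_l$ do not involve $\varphi_1$. The normal derivatives of $\varphi_1$ along an embedded $M$ can be prescribed arbitrarily. Hence all $B_l$ vanish if the integral of $T$ always vanishes.

\begin{lem}\label{int}
{\rm (a)} A natural scalar $I$ of weight $w \ne n$ with conformally invariant integral is the divergence of a natural vector field.

{\rm (b)} If $q \ge 1$ and the integral of $T \in C^{0,q}$ always vanishes, then $T \in \delta C^{1,q}$.
\end{lem}

\begin{proof}
(a) The integral of $(n-w)\varphi I + (sI)(\varphi)$ vanishes. Apply \eqref{parts} and set $\varphi=1$.

(b) By \eqref{parts}, $T = \delta(\varphi_1 V + T'')$. Here $V$ does not involve $\varphi_1$, and no function occurs undifferentiated in $V$ or $T''$. After alternating in $\varphi_2,\dots,\varphi_q$, we have $V \in C^{1,q-1}$. Setting $\varphi_1=1$ gives $\delta V=0$. By Proposition \ref{exact}, $V = \delta S$ with $S \in C^{2,q-1}$. Hence $\delta(\varphi_1 V) = \nabla_b (S^{ba} \nabla_a \varphi_1)$. It remains to alternate in all $q$ functions.
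\end{proof}

\subsection{A duality}

In this subsection and the next, we assume that $d \ge 3$. The conformal algebra $\conf_d \simeq \mathfrak{so}(d+1,1)$ is spanned by the translations $\partial_A$, the rotations, the dilation $x \cdot \partial_x$ and the fields
$$
   K_A = 2x_A \, x \cdot \partial_x - |x|^2 \partial_A .
$$
It acts on symmetric tensors by $\zeta \cdot \gamma = \Lie_\zeta \gamma - \frac2d \Div(\zeta)\gamma$. Similarly, $\conf_n$ acts on polynomial maps $u : \R^n \to \R^m$ by $\zeta \cdot u = \zeta(u) - \frac1n \Div(\zeta) u$. In both cases, the dilation acts by the weight. If $\gamma$ and $u$ have degree $k$ in $x$, then
\begin{align}
   K_A \cdot \gamma & = 2k x_A \gamma - |x|^2 \partial_A \gamma + 2 y_A (x \cdot \partial_y)\gamma - 2 (x \cdot y) \partial_{y_A} \gamma, \label{K-g} \\
   K_a \cdot u & = 2(k-1) x_a u - |x|^2 \partial_a u. \label{K-u}
\end{align}
The span $\T$ of $1$, $x_a$ and $|x|^2$ is invariant under the second action. It is the standard representation of $\conf_n \simeq \mathfrak{so}(n+1,1)$. We obtain representations
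\begin{align*}
   Z_1 & = (\Pol \otimes S^2\R^d)/\{\Lie_\xi g_0 + f g_0\}, \\
   Z_2 & = \{\mbox{polynomial maps } \R^n \to \R^m\}/(\T \otimes \R^m)
\end{align*}
of $\conf_d$ and $\conf_n$, respectively. Their duals are submodules $Z_1^* \subset U_1$ and $Z_2^* \subset U_2$.

\begin{lem}\label{dual}
Let $Z$ be $Z_1$ or $Z_2$. In weights $w \le \min(n,d-1)$, there is a $G$-equivariant isomorphism $Z \to Z^*$ which preserves weights and carries $K_a$ to $D_a$.
\end{lem}

\begin{proof}
Let $w_0=2$ for $Z_1$ and $w_0=1$ for $Z_2$. Then $Z$ vanishes in weights below $w_0$. For $Z_2$, the index $A$ below only takes tangential values. We claim that, for $w_0 < w \le \min(n,d-1)$,
\begin{itemize}
\item[(i)] every element of weight $w$ lies in $\sum_A K_A \cdot Z$,
\item[(ii)] no non-zero element of weight $w$ is annihilated by all $\partial_A$.
\end{itemize}

We start with $Z_1$. If the tensor $\beta$ has degree $w-2$, then \eqref{K-g} gives
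\begin{equation}\label{trace}
   \sum_A K_A \cdot (x_A \beta) = (w-d) |x|^2 \beta .
\end{equation}
So multiples of $|x|^2$ of weight $w$ vanish in $Z_1/\sum K_A \cdot Z_1$. The identity
$$
   \Lie_{|x|^2\xi}\, g_0 = |x|^2 \Lie_\xi g_0 + 4 (x \cdot y)(\xi \cdot y)
$$
shows that multiples of $x \cdot y$ of weight $w$ vanish there as well. By \eqref{K-g}, the same then holds for $x_A\gamma$ with $\gamma \in \N_{w-1}$. These tensors span a non-zero $GL(d)$-submodule of $\N_w$, and hence all of $\N_w$. This proves (i).

For (ii), note that $d > w \ge 3$. Suppose that $\gamma$ has degree $w$ and that all $\partial_A\gamma$ vanish in $Z_1$. The linearized Weyl tensor of $\gamma$ is then constant and of degree $w-2>0$, so it vanishes. Since $d \ge 4$, the Bianchi identity shows that the linearized Schouten tensor is a Codazzi tensor. It is therefore the Hessian of a polynomial $-f$. Now $R'(\gamma - 2fg_0)=0$, and hence $\gamma - 2fg_0 = \Lie_\xi g_0$ for some $\xi$.

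We turn to $Z_2$. If $f$ has degree $w-1$, then \eqref{K-u} gives
$$
   \sum_a K_a \cdot (x_a f) = (w-1-n)|x|^2 f .
$$
If $u$ has degree $w$, then $K_a \cdot u \equiv 2(w-1)x_a u$ modulo multiples of $|x|^2$. These two facts prove (i). If $u$ has degree $w+1 \ge 3$ and all $\partial_a u$ lie in $\T \otimes \R^m$, then $\partial_a u = c_a |x|^2$ with $c_a \in \R^m$. Hence $c_a x_b = c_b x_a$. Since $n \ge w \ge 2$, it follows that $u=0$. This proves (ii).

The rest is the usual argument with the Shapovalov form. We have
$$
   [\partial_B,K_A] = 2(\delta_{AB}\, x\cdot\partial_x + x_A\partial_B - x_B\partial_A).
$$
So the conformal algebra has an anti-involution $\tau$ which interchanges $\partial_A$ and $K_A$, fixes the dilation and is $-1$ on rotations. Let $\zeta$ act on $Z^*$ by the transpose of $\tau(\zeta)$. Then $K_a$ acts as $D_a$. Transposition interchanges (i) and (ii), so $Z^*$ also has both properties.

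Let $Z_{\min}$ be the part of $Z$ of weight $w_0$. An inner product which is invariant under $G$ and the rotations identifies it with the corresponding part of $Z^*$. We obtain $G$-equivariant homomorphisms from the generalized Verma module $\R[K] \otimes Z_{\min}$ to $Z$ and to $Z^*$. By (i), both are surjective in the given range of weights. By (ii), the kernel of either map in weight $w$ consists of the elements annihilated by all products of $w-w_0$ translations. Thus the two kernels coincide.
\end{proof}

For even $d$, the exceptional weight $w=d$ in \eqref{trace} is that of the Fefferman--Graham obstruction tensor (compare \cite{GH}). We shall not need this weight.

\subsection{The cohomology of the conformal variation}

\begin{prop}\label{vanish}
{\rm (a)} Let $q \ge \max(j,1)$ and $j+m \ge 1$. Then $H^q(C^{j,\bullet},s)=0$ unless $j=q=n/2$. In that case, its dimension is at most one.

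{\rm (b)} Let $m \ge 1$ and $w \le n$. Then $H^q(\B_w^G,s)=0$ for $q \ge 1$.
\end{prop}

\begin{proof}
Both claims concern the multiplicity of $\Lambda^j\R^n$ in $H^q(\B_w,s)$, with $w=n-j$ in (a) and $j=0$ in (b). In both cases, $q \ge 1$ and $w \le \min(n,d-1)$.

{\em Step 1: the leading part of $s$.} Let $\psi(p)=0$. The normal coordinates of $e^{2t\psi}g$ differ from those of $g$ by diffeomorphisms with a generator $\xi = O(|x|^2)$ at $t=0$. The Taylor coefficients of $\xi$ are linear in those of $\psi$ and polynomial in those of $\gamma$. We have
\begin{equation}\label{var}
   \gamma^\bullet = 2\psi g + \Lie_\xi g, \qquad \varphi^\bullet = \xi(\varphi), \qquad
   (u^i)^\bullet = (\xi^a \partial_a u^i - \xi^i)(x,u(x)).
\end{equation}
For $\psi = x_A$, the condition $\gamma^\bullet \in \N$ and the identity $\Lie_{K_A}g_0 = 4x_Ag_0$ give $\xi = -\frac12 K_A + O(\gamma)$.

Let $\phi_A \in \Phi$ be the linear form $\varphi \mapsto \partial_A\varphi(0)$, and let $\Phi'$ be the part of $\Phi$ of weight at least $2$. We now filter $\B$ by means of the degrees
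$$
   \deg U_1 = \deg \Phi' = 2, \qquad \deg U_2 = \deg \phi_i = 1, \qquad \deg \phi_a = 0 .
$$
Elements of $U_1$ vanish on all $\Lie_\xi g_0$. So \eqref{var} yields, up to terms of higher degree,
\begin{equation}\label{s-gen}
\begin{aligned}
   sv & = s_0 v - \tfrac12 \textstyle\sum_a \phi_a \, v(K_a \cdot \gamma), & (s_0v)(\psi) & = v(2\psi g_0) && (v \in U_1), \\
   sv & = s_0 v - \tfrac12 \textstyle\sum_a \phi_a \, v(K_a \cdot u), & s_0 v & = -\tfrac12 \textstyle\sum_i v(|x|^2 e_i)\phi_i && (v \in U_2).
\end{aligned}
\end{equation}
Here $(e_i)$ is the standard basis of $\R^m$.

Next, we consider $s$ on $\Phi$. Since $\xi = O(|x|^2)$, we have $s\phi_A=0$. For linear $\varphi$ and $\psi$, the quadratic part of $\xi(\varphi)$ is $-\varphi\psi + \frac12|x|^2 (d\varphi,d\psi)$. This is symmetric in $\varphi$ and $\psi$, so $s$ also vanishes on the part of $\Phi$ of weight $2$. If $f \in \Phi$ has weight at least $3$, then every monomial in $sf$ consists of two factors from $\Phi$ and possibly some factors from $U_1$. By its weight, it contains a factor of degree $2$. If its total degree is $2$, it must contain some $\phi_a$.

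Thus $s$ preserves the filtration, and the induced differential has the form $s_0+s_1$. Here $s_0$ is the derivation defined by \eqref{s-gen} and $s_0\Phi=0$. It preserves the number of factors $\phi_a$, whereas $s_1$ increases it.

{\em Step 2: removal of an acyclic factor.} By Liouville's theorem, $fg_0 = \Lie_\xi g_0$ forces $f$ to be affine. Hence $s_0$ maps $U_1$ onto $\Phi'$ with kernel $Z_1^*$. It maps $U_2$ onto the span of the $\phi_i$ with kernel $Z_2^*$. Let $Y$ be a complement to $Z_1^* \oplus Z_2^*$ in $U_1 \oplus U_2$. Then
$$
   \B = \mathcal{A} \otimes S(Y) \otimes \Lambda(s_0Y), \qquad \mathcal{A} = \Lambda(\phi_1,\dots,\phi_n) \otimes S(Z_1^* \oplus Z_2^*).
$$
The $s_0$-cohomology of $S(Y) \otimes \Lambda(s_0Y)$ is $\R$. By \eqref{s-gen}, $\mathcal A$ is a subcomplex for $s_0+s_1$ with differential $-\frac12\sum_a \phi_a K_a^t$, where the transpose $K_a^t$ acts as a derivation. Filtering by the number of factors $\phi_a$ shows that $\mathcal A \subset (\B,s_0+s_1)$ induces an isomorphism in cohomology. Both filtrations are finite in each weight. Hence $H^q(\B_w,s)$ is isomorphic, as a representation of $G$, to a subrepresentation of $H^q(\mathcal A)_w$.

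{\em Step 3: duality.} The complex $\mathcal A$ is a sum of direct summands of the duals of the Koszul complexes of the operators $K_a$ on $Z_1^{\otimes k} \otimes Z_2^{\otimes l}$, one for each pair $(k,l)$. In total weight $w$, these involve only elements of $Z_1$ and $Z_2$ of weight at most $w$. Moreover, only pairs with $r = 2k+l \le w$ contribute. By Lemma \ref{dual}, we may replace $(Z_1,Z_2,K_a)$ by $(Z_1^*,Z_2^*,D_a)$.

The definition of $Z_2$ shows that $Z_2^*$ is a first syzygy of $(\T \otimes \R^m)^*$. The exact sequence
$$
   0 \to \conf_d \to \Pol \otimes \R^d \to \Pol \otimes S^2_0\R^d \to Z_1 \to 0
$$
shows that $Z_1^*$ is a second syzygy of $\conf_d^*$. Real representations of $G$ are self-dual. So, by Lemma \ref{syz}, $H^q(\B_w,s)$ embeds into
\begin{equation}\label{bound}
   \bigoplus_{r = 2k+l \le w} H_{q+r}(F_{k,l})_w, \qquad F_{k,l} = \big(\conf_d^{\otimes k} \otimes (\T \otimes \R^m)^{\otimes l}\big)^*.
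\end{equation}

{\em Step 4: Kostant's theorem.} The space $F_{k,l}$ is a finite-dimensional representation of $\conf_n$. Up to sign, the $D_a$ are the translations and the weight is the eigenvalue of the dilation. We use the following consequence of Kostant's formula for the Laplacian in Lie algebra homology \cite[Theorem 5.7]{K}. Let $F$ be an irreducible finite-dimensional representation of $\mathfrak{so}(n+2,\mathbb C)$. If an $\mathfrak{so}(n)$-type with Casimir eigenvalue $\kappa$ occurs in $H_*(F)$ in weight $w$, then the Casimir eigenvalue of $F$ is $w(w-n)+\kappa$. The Casimir operator of $\mathfrak{so}(N)$ is normalized to act on $\Lambda^j\R^N$ by $j(N-j)$. It is positive on every non-trivial $F$.

In our case, this eigenvalue is $w(w-n)+j(n-j)$. It is negative for $j=0$ and $0<w<n$. This proves (b) for these $w$. The case $w=0$ is trivial, and the case $w=n$ is contained in (a).

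In (a), the eigenvalue is zero. So only the $\conf_n$-invariants of $F_{k,l}$ contribute to \eqref{bound}. Since $\conf_d \simeq \Lambda^2(\T \oplus \R^m)$, the space $F_{k,l}$ is a sum of direct summands of tensor powers of $\T$ of order at most $r$. We have $r \le n < \dim\T$. By Weyl's theorem, the invariants are therefore formed from the metric of $\T$ alone, and $O(n)$ acts trivially on them. Their contribution to \eqref{bound} is a multiple of $\Lambda^{q+r}\R^n$, in weight $q+r$. The exterior powers of $\R^n$ are irreducible and pairwise inequivalent under $O(n)$. Hence we need $q+r=j$ and $q+r=n-j$. Since $q \ge j$, this forces $r=0$ and $j=q=n/2$. Finally, $F_{0,0}=\R$ gives multiplicity one.
\end{proof}

\subsection{The decomposition}

Scalars which are odd under reversal of the orientation of $TM$ are not covered by the double complex. We treat them by counting indices, as in Gilkey's characterization of the Pontryagin forms \cite{ABP}.

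\begin{lem}\label{odd}
Let $I \in \B^0_w$ transform by the determinant under $O(n)$. Then $I=0$ if $w<n$, and $sI=0$ if $w=n$.
\end{lem}

\begin{proof}
By Weyl's theorem, $I$ is a linear combination of products of Taylor coefficients in which $n$ tangential indices are alternated and the other tangential indices are contracted in pairs. A coefficient of $u$ is symmetric, so it carries at most one alternated index. A coefficient of $\gamma$ has two groups of symmetric indices, so it carries at most two. Hence $w \ge n$ if $I \ne 0$.

If $w=n$, then each factor is either $L$ with one alternated index or $\bar R$ with two. Let $(\theta_A)$ be the coframe restricted to $TM$, so that $\theta_i=0$. By the first Bianchi identity, $I dvol_h$ is a linear combination of wedge products of the forms
$$
   \lambda^i_a = \sum_b L^i_{ab}\theta_b \quad \mbox{and} \quad \Omega_{AB} = \sum_{a,b} \bar R_{ABab}\,\theta_a \wedge \theta_b,
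$$
with all tangential indices contracted in pairs. The conformal variation of $\lambda^i_a$ is a multiple of $\theta_a$. That of $\Omega_{AB}$ has the form $\theta_A \wedge \eta_B - \theta_B \wedge \eta_A$. Since $\Omega_{aa}=0$, each term in the variation of $I dvol_h$ contains a form $\theta_a$ contracted with another factor. But $\sum_a \theta_a \wedge \lambda^i_a=0$ and $\sum_a \theta_a \wedge \Omega_{aB}=0$.
\end{proof}

We now carry out the descent. Let
$$
   \HH^{j,q} = \{T \in C^{j,q} : sT \in \delta C^{j+1,q+1}\} \big/ \big(\delta C^{j+1,q} + sC^{j,q-1}\big).
$$
Suppose that $sT=\delta T'$. Then $\delta sT'=0$. By Proposition \ref{exact}, $sT'$ is a divergence, and $T'$ is unique up to a divergence. If $T = \delta S + sS'$, we may take $T'=sS$. Hence $T \mapsto T'$ is well defined on classes, and we get a sequence
\begin{equation}\label{descent}
   H^q(C^{j,\bullet},s) \to \HH^{j,q} \to \HH^{j+1,q+1}.
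\end{equation}
It is exact: if $T' = sS + \delta S''$, then $s(T-\delta S)=0$. Note also that $\HH^{j,q}=0$ for $j>n$.

\begin{proof}[Proof of Theorem \ref{main}]
The components of $I$ of fixed weight and fixed parities again satisfy the hypothesis, so we treat them separately. By Lemma \ref{int}(a) and Lemma \ref{odd}, we may assume that $I \in C^{0,0}$ for $G = O(n) \times SO(m)$. For $d \le 2$, the only scalars of weight $n$ are the multiples of the Gauss curvature of a surface and of the geodesic curvature of a curve in a surface. The former is $\Pf$, and the integral of the latter is not conformally invariant. So let $d \ge 3$.

By Lemma \ref{int}(b), applied to $sI$, the scalar $I$ defines a class in $\HH^{0,0}$. By \eqref{descent}, the quotient of $\HH^{0,0}$ by the classes of local conformal invariants has dimension at most
$$
   \dim \HH^{1,1} \le \sum_{q \ge 1} \dim H^q(C^{q,\bullet},s).
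$$
By Proposition \ref{vanish}(a), this sum is zero for odd $n$ and at most one for even $n$.

For even $n$, the Pfaffian defines a non-zero element of the quotient. Indeed, the equator $S^n$ of the round sphere $S^d$ is locally conformally equivalent to $\R^n \subset \R^d$. So all local conformal invariants of weight $n$ vanish on it, whereas $\chi(S^n) \ne 0$. Thus $\Pf$ spans the quotient, and \eqref{deco} follows. Projecting \eqref{deco} to the parity of $I$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anomaly}]
Suppose first that $A$ is odd under reversal of the orientation of $TM$. We apply \eqref{parts}, where now $B_l$ has weight $n-l$. By Lemma \ref{odd}, $B_l=0$ for $l \ge 1$, and $B_0$ is a local conformal invariant. This proves the claim in this case.

Now let $A$ be independent of that orientation. The symmetry assumption with $\varphi=1$, together with scale invariance, shows that $\int_M A(1) dvol_h$ is conformally invariant. Take any decomposition $A(1) = c\Pf + \I + \delta(V)$ as in Theorem \ref{main}, and set
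$$
   A'(\varphi) = A(\varphi) - \varphi A(1) - d\varphi(V).
$$
Then $A' \in C^{0,1}$, and $A(\varphi)$ has the same integral as $\varphi(c\Pf+\I) + A'(\varphi)$. The variation of $\Pf dvol_h$ has the form $S^{ab}\nabla_a\nabla_b\psi \, dvol_h$, where the Lovelock tensor $S$ is symmetric and divergence-free. So $\varphi \mapsto \varphi(c\Pf+\I)$ satisfies the symmetry assumption, and hence the integral of $sA'$ vanishes. By Lemma \ref{int}(b), $A'$ defines a class in $\HH^{0,1}$. But \eqref{descent} and Proposition \ref{vanish}(a) give
$$
   \dim \HH^{0,1} \le \sum_{j \ge 0} \dim H^{j+1}(C^{j,\bullet},s) = 0.
$$
Therefore $A'=sE$ modulo divergences for some $E \in C^{0,0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Q}]
We decompose ${\bf Q}_n$ by Theorem \ref{main}. For even $n$, the equator of the unit sphere $S^{n+1}$ has ${\bf Q}_n = (n-1)!$ and $\Pf = (n-1)!!$. This determines $c$. By \eqref{Q-law} and the self-adjointness of ${\bf P}_n$, the preceding proof applies to $A(\varphi) = \varphi {\bf Q}_n$ and this decomposition. It yields $E_n$.
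\end{proof}

\begin{proof}[Proof of Corollary \ref{boundary}]
Theorem \ref{main} with $m=0$ gives $I = c'\Pf + \I + \delta(V)$ on $X$. We apply the divergence theorem and the Chern--Gauss--Bonnet formula with boundary. The functional becomes the sum of a multiple of $\chi(X)$, the integral of $\I$, and the integral over $\partial X$ of a natural scalar. The last integral is then conformally invariant, in particular for all metrics on a hemisphere. So Theorem \ref{main} with $m=1$ applies to it. Finally, $\chi(\partial X) = 2\chi(X)$ for even $n$.
\end{proof}

\subsection{The local invariants}

It remains to prove Theorem \ref{local}. Let $n \ge 2$, $m \ge 1$ and $G = O(n) \times O(m)$. Let $\mathcal E$ be the set of Taylor series $(\gamma,u)$ for which $\overline{\Ric}$ and the mean curvature vanish to infinite order. The corresponding linearized solutions form two spaces. The space $Y_1 \subset \N$ is the kernel of the linearized Einstein tensor $\operatorname{Ein}'$. The space $Y_2$ is spanned by the homogeneous harmonic maps $\R^n \to \R^m$ of degree at least $2$.

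\begin{lem}\label{solutions}
For $k \ge 2$, the sequence
\begin{equation}\label{Ein}
   0 \to (Y_1)_k \to \N_k \xrightarrow{\operatorname{Ein}'} \Pol_{k-2} \otimes S^2\R^d \xrightarrow{\Div} \Pol_{k-3} \otimes \R^d \to 0
\end{equation}
is exact. For $(\gamma,u) \in \mathcal E$, the orthogonal projections of the homogeneous components of $\gamma$ and $u$ to $Y_1$ and $Y_2$ can be prescribed arbitrarily.
\end{lem}

\begin{proof}
Since $\operatorname{Ein}'$ vanishes on all $\Lie_\xi g_0$, it has the same image on $\N_k$ as on $\Pol_k \otimes S^2\R^d$. We take adjoints for the Fischer product. Up to a constant, the adjoint of $\Div$ is $\xi \mapsto (x\cdot y)(\xi \cdot y)$, which is injective. The adjoint of $\operatorname{Ein}'$ is multiplication by its symbol, which is a symmetric matrix. If $\beta$ lies in its kernel, then $\beta$ is also annihilated by the symbol of the linearized Ricci tensor, because $d \ne 2$. This gives $|x|^2\beta = (x \cdot y)(\eta \cdot y)$ with a polynomial vector field $\eta$. Hence $x \cdot y$ divides $\beta$, that is, $\beta$ lies in the image of the adjoint of $\Div$. This proves exactness.

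Suppose that the components of $\gamma$ of degree less than $k$ have been chosen so that the Einstein tensor is $O(|x|^{k-2})$. By the Bianchi identity, its part of degree $k-2$ is divergence-free. By \eqref{Ein}, it can be removed by a component in $\N_k$ with any prescribed projection to $Y_1$. This constructs $\gamma$. In degree $k-2$, the minimal submanifold equation then prescribes the Laplacian of the degree $k$ component of $u$ in terms of $\gamma$ and the lower components of $u$. The Laplacian is surjective on polynomials, so the harmonic parts are free.
\end{proof}

\begin{lem}\label{restrict}
We have $\tilde J = J$ on $\mathcal E$.
\end{lem}

\begin{proof}
As observed in \cite{CGK}, for a minimal submanifold of a Ricci-flat manifold the ambient data are
$$
   \tilde g = 2\,dt\,dv + t^2 g, \qquad \tilde M = \R_+ \times M \times \R .
$$
Here $v=t\rho$ in the usual ambient coordinates $(t,x,\rho)$, and $M$ sits at $t=1$, $v=0$. For an element of $\mathcal E$, these data solve the ambient equations up to terms which vanish to infinite order at $p$. The Taylor coefficients in $\rho$ which enter $\tilde J$ are determined recursively by these equations. So the displayed data compute $\tilde J(p)$.

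Besides those of $g$, the non-zero Christoffel symbols of $\tilde g$ are $\Gamma^A_{tB} = t^{-1}\delta^A_B$ and $\Gamma^v_{AB} = -t g_{AB}$. Consider a covariant tensor $T$ which is independent of $v$ and vanishes whenever $\partial_v$ is inserted. Its covariant derivative has the same two properties, and the components of the latter along $X$ are the $g$-covariant derivatives of the components of $T$ along $X$. The same holds on $\tilde M$. As covariant tensors, the ambient curvature and second fundamental form are $t^2\bar R$ and $t^2L$, so this applies to all their derivatives. Since $\tilde g^{-1} = 2\partial_t\partial_v + t^{-2}g^{-1}$, only the components along $X$ contribute to a complete contraction. Setting $t=1$ proves the claim.
\end{proof}

We now count the local invariants by means of characters. Similar counts of conformal primaries are familiar in field theory \cite{HLMM}.

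\begin{lem}\label{count}
For $w \le n$, the space of even local conformal invariants of weight $w$ has the same dimension as $S(Y_1^* \oplus Y_2^*)^G_w$.
\end{lem}

\begin{proof}
By Proposition \ref{vanish}(b), the first dimension is $\sum_q (-1)^q \dim (\B^q_w)^G$. We compute in the $\lambda$-ring of symmetric functions in two alphabets $\sa$ and $\sbb$, which stand for $\R^n$ and $\R^m$ \cite[Chapter I]{M}. A variable $z$ records the weight. We write $\Sym = \sum_k S^k$, so that $\Sym(-z\sa) = \sum_j (-z)^j \Lambda^j\sa$. Let $\scc = \sa+\sbb$ and $\sigma = \Sym(z\scc)$. The alternating sum of the characters of the $\B^q$ is $\Sym(-z\sa) \Sym(v_1+v_2)$, where
\begin{align*}
   v_1 & = \sum_{k \ge 2} z^k \big(S_{(k,2)}\scc - S^k\scc\big)
        = \sigma \, (S^2\scc - 1 - z^{-1}\scc) + z^{-1}\scc + \Lambda^2\scc + 1 + z\scc, \\
   v_2 & = z^{-1} \sbb \, \big(\Sym(z\sa) - 1 - z\sa - z^2\big).
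\end{align*}
The Schur functions $S_\lambda\sa$ which occur in $v_1$ have at most two rows and occur in weight at least $2$. Those in $v_2$ have at most one row and occur in weight at least $1$. By the Littlewood--Richardson rule, those which occur in $\Sym(v_1+v_2)$ in weights up to $n$ have at most $n$ rows.

For such $\lambda$, we claim that
\begin{equation}\label{shift}
   \int_{O(n)} \Sym(-z\sa) \, S_\lambda \sa = (-z)^{o(\lambda)} = \int_{O(n)} S_\lambda(\sa - z),
\end{equation}
where $o(\lambda)$ is the number of rows of odd length. Indeed, for $\mu$ with at most $n$ rows, the integral of $S_\mu\sa$ is $1$ if all rows of $\mu$ are even and $0$ otherwise. By Pieri's rule, the left integrand is the sum of the terms $(-z)^jS_\mu\sa$, where $\mu$ arises from $\lambda$ by adding $j$ boxes in distinct rows. The right integrand is the corresponding sum for the removal of boxes. In either case, $\mu$ has even rows exactly when the rows changed are the odd rows of $\lambda$. This proves \eqref{shift}.

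So, in weights up to $n$, we may drop the factor $\Sym(-z\sa)$ if we substitute $\sa - z$ for $\sa$. This substitution commutes with $\Sym$, and it gives
$$
   \sigma \mapsto (1-z^2)\sigma, \qquad S^2\scc \mapsto S^2\scc - z\scc, \qquad \Lambda^2\scc \mapsto \Lambda^2\scc - z\scc + z^2 .
$$
Hence
\begin{align*}
   v_1 & \mapsto \big[\sigma\,(S^2\scc - z^{-1}\scc) + z^{-1}\scc + \Lambda^2\scc\big] - z^2\sigma S^2\scc + z^3\sigma\scc, \\
   v_2 & \mapsto z^{-1}\sbb\,\big((1-z^2)\Sym(z\sa) - 1 - z\sa\big).
\end{align*}
The square bracket is the character of $\N$. By \eqref{Ein}, the first line is the character of $Y_1$. The second line is the character of $Y_2$. Integrating over $G$ and taking the coefficient of $z^w$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By means of the orthogonal projections, we regard the elements $J \in S(Y_1^* \oplus Y_2^*)^G_w$ as even natural scalars. By Lemma \ref{solutions}, each of them is determined by its restriction to $\mathcal E$. By Lemma \ref{restrict}, that restriction is also the restriction of the local conformal invariant $\tilde J$. So restriction to $\mathcal E$ has rank at least $\dim S(Y_1^* \oplus Y_2^*)^G_w$ on the space of even local conformal invariants of weight $w$. By Lemma \ref{count}, it is injective on this space. Together with Lemma \ref{restrict}, this is the assertion.
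\end{proof}

\end{document}
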